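\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,mathtools,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\pr}{pr}

\newcounter{intro}
\newtheorem{introthm}[intro]{Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{strategy}[subsection]{Strategy}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}
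\numberwithin{equation}{subsection}

\begin{document}

\title{The rank conjecture for abelian $p$-groups of large exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank conjecture predicts that $(\Z/p^m)^r$ can act freely on a product of $k$ spheres only when $r\leqslant k$. It is known for $p=2$, and for primes that are large compared with the dimension $d$ of the product. We prove it at every prime when the spheres are simply connected and $p^{m-1}\geqslant 2kd$, so that $m$ need only be logarithmic in $d$. This is deduced from a mod $p$ form of the Allday--Halperin inequality, valid for finite complexes whose loop homology has polynomial growth. The case $m=1$, which is the full conjecture, is not settled here.
\end{abstract}

\maketitle

\section*{Introduction}

Smith \cite{Smith} proved that a finite abelian group acting freely on a sphere is cyclic. The \emph{rank conjecture} extends this to products: if $(\Z/p)^r$ acts freely on $S^{n_1}\times\cdots\times S^{n_k}$, then $r\leqslant k$. Equivalently, every finite abelian group acting freely on such a product is generated by $k$ elements. The corresponding statement for tori is a theorem of Allday and Halperin \cite{AH}. They proved more: the rank of a torus acting freely on a simply connected, rationally elliptic finite complex is at most the dimension of its odd rational homotopy. That dimension is also the order of growth of the rational homology of the loop space.

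For finite groups, the case of two spheres is due to Heller \cite{Heller}. Spheres of equal dimension were treated by Carlsson \cite{Carlsson} for homologically trivial actions, and by Adem and Browder \cite{AB} for arbitrary actions at odd primes. Okutan and Yal\c{c}\i n \cite{OY} handled homologically trivial actions on spheres whose dimensions are large and close together. With no restriction on the dimensions, Hanke \cite{Hanke} proved the conjecture for $p>3(n_1+\cdots+n_k)$, and the case $p=2$ follows from VandeBogert's recent proof of Carlsson's conjecture \cite{VandeBogert}.

The groups $(\Z/p^m)^r$ approximate a torus when either $p$ or $m$ is large. Hanke's theorem concerns the first of these regimes. This paper is about the second, in which the prime is allowed to be small. Throughout, group actions are on finite CW complexes and are cellular; this includes smooth actions on closed manifolds.

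\begin{introthm}\label{intro:spheres} (See Corollary \ref{c:spheres}.)
Let $X$ be a finite complex of dimension $d$ that is homotopy equivalent to a product of $k$ simply connected spheres, and let $p$ be any prime. If $(\Z/p^m)^r$ acts freely on $X$ and
\[
p^{m-1}\geqslant 2kd,
\]
then $r\leqslant k$.
\end{introthm}

Nothing is assumed about the action on homology, and the bound on $r$ is attained. Together with Hanke's theorem, this proves the rank conjecture for $(\Z/n)^r$, acting on a simply connected product of spheres of dimension $d$, for every prime power $n\geqslant d^4$ (see Corollary \ref{c:primepower}).

The proof uses the spheres only through their loop homology, and it gives the following analogue of the Allday--Halperin inequality.

\begin{introthm}\label{intro:elliptic} (See Theorem \ref{t:main} and Fact \ref{f:FHT}.)
Let $X$ be a simply connected finite complex of dimension $d$, and suppose that
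\[
\sum_{i\leqslant n}\dim \h_i(\Omega X;\F_p)=O(n^k)
\]
for an integer $k\geqslant 1$. Let $G$ be a finite abelian $p$-group that acts freely on $X$ and trivially on $\h_*(\Omega X;\F_p)$. If $q\geqslant d$ is a power of $p$, then the subgroup of $q$th powers in $G$ is generated by $k$ elements.
\end{introthm}

These results fall short of the full rank conjecture, since they say nothing about groups of exponent $p$. In the generality of Theorem \ref{intro:elliptic} some passage to powers is unavoidable (see Example \ref{e:lie}).

Our method is Smith theory for a cyclic tensor power. Walker \cite{Walker} bounded Betti numbers by estimating a tensor square in two ways, and VandeBogert \cite{VandeBogert} obtained such bounds for differential modules in characteristic two. Here the tensor factors are placed around a circle, as in the work of B\"okstedt, Hsiang and Madsen \cite{BHM}, Kaledin \cite{Kaledin}, and Lipshitz and Treumann \cite{LT} on Hochschild homology. The $p$th tensor power then multiplies the size of homology by at most $p^k$, while its fixed set has one component for each $g\in G$ with $g^p=1$. The hypothesis on the exponent serves to show that enough of these components have the same size.

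Section \ref{s:kernels} recalls local systems and their traces, and Section \ref{s:smith} proves the Smith inequality. In Section \ref{s:main} we compare the fixed components and deduce the two theorems. Section \ref{s:examples} contains examples.

\section{Kernels and their traces}\label{s:kernels}

Fix a prime $p$, set $\F=\F_p$, and let $\D$ be the derived $\infty$-category of $\F$. Homology has coefficients in $\F$ unless stated otherwise. For $V$ in $\D$ we write
\[
h(V)\coloneqq\sum_i\dim_\F \h_i(V).
\]
A \emph{local system} on a space $Z$ is a functor $M$ from the homotopy type of $Z$ to $\D$. Its colimit and limit are denoted $C_*(Z;M)$ and $C^*(Z;M)$. Pullback along a map $f$ has a left adjoint $f_!$, which satisfies the projection formula and base change for homotopy pullback squares.

Until the end of the proof of Theorem \ref{t:main}, $X$ is a simply connected finite complex of dimension $d$ with a free action of a finite abelian $p$-group $G$, written multiplicatively. Set $Y=X/G$, so that $\pi_1Y=G$. After replacing $Y$ by a homotopy equivalent complex of the same dimension, we may assume that it is a finite simplicial complex with ordered vertices. The group $G$ acts diagonally on the powers of $X$.

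\begin{definition}
A \emph{kernel} is a local system on $X^2/G$. We write $M(x,y)$ for the value of a kernel $M$ at $[x,y]$. The \emph{convolution} of two kernels is
\[
M\circ N\coloneqq(\pr_{13})_!\,(\pr_{12}^*M\otimes\pr_{23}^*N),
\]
where $\pr_{ij}\colon X^3/G\to X^2/G$ are the projections. Convolution is associative and exact in each variable. Its unit is $\Delta\coloneqq\delta_!\F$, where $\delta\colon Y\to X^2/G$ is the diagonal. Thus $\Delta(x,y)$ is the complex of chains on the space of paths from $x$ to $y$ in $X$.
\end{definition}

\begin{definition}
For $g\in G$, let $\delta_g\colon Y\to X^2/G$ send $[x]$ to $[x,gx]$; this is well defined because $G$ is abelian. The \emph{$g$-twisted trace} of a kernel $M$ is
\[
\tr_g(M)\coloneqq C_*(Y;\delta_g^*M).
\]
By base change, for any kernels $M_1,\ldots,M_n$ one has
\begin{equation}\label{e:necklace}
\tr_g(M_1\circ\cdots\circ M_n)\simeq C_*\big(X^n/G;\ M_1(x_1,x_2)\otimes\cdots\otimes M_{n-1}(x_{n-1},x_n)\otimes M_n(x_n,gx_1)\big).
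\end{equation}
\end{definition}

\begin{example}\label{ex:loops}
Let $\cL$ be the local system on $Y$ whose value at $y$ is the complex of chains on the space of loops based at $y$. A loop at $[x]$ lifts to a path from $x$ to $gx$ for a unique $g$, so
\[
\cL\simeq\bigoplus_{g\in G}\delta_g^*\Delta.
\]
The complexes $\tr_g(\Delta)$ therefore compute the homology of the components of the free loop space of $Y$.
\end{example}

\begin{remark}\label{r:sections}
Cohomology classes of $\cL$ give maps of kernels, in two ways that we will use.
\begin{enumerate}
\item\label{r:central} Suppose $\zeta\in\h_a(\Omega X)\subseteq\h_a(\Omega Y)$ is the restriction to a point of a class in $\h^{-a}(Y;\cL)$. The component of this class in $\delta^*\Delta$ is adjoint to a map $z\colon\Sigma^a\Delta\to\Delta$. For a kernel $M$, the homology of $M(x,x)$ is a module over $\h_*(\Omega X)$ through the second variable, and $M\circ z$ induces multiplication by $\zeta$ on it, up to sign. Indeed, convolution with $z$ is natural in the local system $M(x,-)$ on $X$, and the assertion holds for the free module $\Delta(x,-)$.

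\item\label{r:untwist} Suppose $g\in\h_0(\Omega Y)=\F G$ is the restriction to a point of a class in $\h^0(Y;\cL)$. Then
\[
\tr_g(M)\simeq\tr_1(M)\quad\text{for every kernel }M.
\]
To see this, let $M^g$ be the pullback of $M$ along $[x,y]\mapsto[x,gy]$. One has $\tr_g(M)=\tr_1(M^g)$ and $M^g\simeq M\circ\Delta^g$. The component of the given class in $\delta_g^*\Delta=\delta^*\Delta^g$ is adjoint to a map $\Delta\to\Delta^g$. On $\{x\}\times X$ this is a map between free modules of rank one over $C_*(\Omega X)$, and it sends the generator to the class of a path. Hence it is an equivalence.
\end{enumerate}
\end{remark}

\begin{definition}
Let $k\geqslant1$. We say that $X$ has \emph{loop rank at most $k$} if $\h_*(\Omega X)$ is a finitely generated module over a subalgebra generated by $k$ central homogeneous elements of positive even degree.
\end{definition}

\begin{fact}\label{f:FHT}
F\'elix, Halperin and Thomas \cite{FHT} proved that if the mod $p$ loop homology of a simply connected finite complex has polynomial growth, then it is a finitely generated module over a central polynomial subalgebra on finitely many generators. Comparing growth rates shows that $X$ has loop rank at most $k$ if and only if $\sum_{i\leqslant n}\dim\h_i(\Omega X)=O(n^k)$.
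\end{fact}

\section{A Smith inequality for traces}\label{s:smith}

Let $C_p$ be the cyclic group of order $p$. For an object $W$ of $\D$ with an action of $C_p$, we write $W^{tC_p}$ for the Tate construction, regarded as a spectrum.

\begin{fact}\label{f:tate}
We need the following properties.
\begin{enumerate}
\item\label{f:tate1} The Tate construction is exact and vanishes on induced objects. Every homotopy group of $\F^{tC_p}$ has order $p$. If $h(W)$ is finite, then $W$ is an iterated extension of $h(W)$ shifts of the trivial module, and so $\dim_\F\pi_0(W^{tC_p})\leqslant h(W)$.
\item\label{f:tate2} The functor $T(V)\coloneqq(V^{\otimes p})^{tC_p}$ from $\D$ to spectra is exact; see \cite[2.2.3]{Lurie}, and also \cite[III.1.1]{NS}. In particular it commutes with colimits over finite complexes. If $h(V)$ is finite, then $V$ is a sum of shifts of $\F$, and so $\dim_\F\pi_0T(V)=h(V)$.
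\end{enumerate}
\end{fact}

\begin{notation}\label{n:koszul}
Given maps of kernels $z_i\colon\Sigma^{a_i}\Delta\to\Delta$ for $1\leqslant i\leqslant k$, set $K_i=\cone(z_i)$. For a permutation $w$ of $\{1,\ldots,k\}$, set
\[
K_w\coloneqq K_{w(1)}\circ\cdots\circ K_{w(k)}.
\]
\end{notation}

\begin{lemma}\label{l:smith}
Suppose that $h(\tr_g K_w)$ is finite for all $g$ and $w$. Then
\[
\sum_{g\in G,\ g^p=1}h\big(\tr_g(K_1\circ\cdots\circ K_k)\big)\ \leqslant\ p^k\max_w h(\tr_1K_w).
\]
\end{lemma}

\begin{proof}
Let $\mu$ denote the maximum on the right. Set $Z=X^{pk}/G$, with coordinates $x_j$ indexed by $j\in\Z/pk$, and let $C_p$ act on $Z$ by shifting the indices by $k$. This makes $Z$ a finite $C_p$-CW complex. Let $e_j\colon Z\to X^2/G$ be the map with value $[x_j,x_{j+1}]$. For $1\leqslant i\leqslant k$, the map
\[
\varepsilon_i\coloneqq(e_i,e_{i+k},\ldots,e_{i+(p-1)k})\colon Z\longrightarrow(X^2/G)^p
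\]
is equivariant for cyclic permutation of the factors. The external power $M^{\boxtimes p}$ of a kernel is a $C_p$-equivariant local system on $(X^2/G)^p$, functorially in $M$. We may therefore form
\[
N\coloneqq\bigotimes_{i=1}^k\varepsilon_i^*\cone(z_i^{\boxtimes p})
\qquad\text{and}\qquad
W\coloneqq C_*(Z;N),
\]
and $W$ has an action of $C_p$. We estimate $\pi_0(W^{tC_p})$ in two ways.

First forget the action. The map $z_i^{\boxtimes p}$ is the composite of $p$ maps, each of which applies $z_i$ in a single factor. Its cone is thus an iterated extension of $p$ local systems, each a shift of one of the form $\Delta\boxtimes\cdots\boxtimes K_i\boxtimes\cdots\boxtimes\Delta$. It follows that $W$ is an iterated extension of $p^k$ shifts of complexes
\[
C_*\Big(Z;\bigotimes_{j\in\Z/pk}e_j^*M_j\Big),
\]
in which each $K_i$ occupies exactly one position and all the other $M_j$ are $\Delta$. Since $\Delta$ is the unit for convolution, (\ref{e:necklace}) identifies each such complex with $\tr_1K_w$ for some $w$. By Fact \ref{f:tate}(\ref{f:tate1}),
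\begin{equation}\label{e:upper}
\dim_\F\pi_0(W^{tC_p})\leqslant h(W)\leqslant p^k\mu.
\end{equation}

Next we restrict to the fixed set. A point of $Z$ is fixed exactly when there is a $g\in G$ with $x_{j+k}=gx_j$ for all $j$. As $G$ acts freely on $X$, this $g$ is unique and satisfies $g^p=1$. Hence
\[
Z^{C_p}=\coprod_{g^p=1}Z_g,\qquad\text{where }Z_g\cong X^k/G\text{ via }[x_1,\ldots,x_k].
\]
The space $Z$ is obtained from $Z^{C_p}$ by attaching finitely many free cells. These contribute induced objects, so
\[
W^{tC_p}\simeq\bigoplus_{g^p=1}C_*(Z_g;N)^{tC_p}.
\]

On $Z_g$ the maps $e_i,e_{i+k},\ldots$ coincide, so $\varepsilon_i$ factors through the diagonal of $(X^2/G)^p$. Consequently $\varepsilon_i^*(M^{\boxtimes p})$ restricts to $(e_i^*M)^{\otimes p}$ with its permutation action. Let $U$ be the $k$-dimensional cube of local systems on $Z_g$ obtained by tensoring the maps $e_i^*z_i$. We have shown that $N|_{Z_g}$ is the total cofiber of the cube obtained by raising every vertex of $U$ to the $p$th tensor power. Total cofibers and colimits over $Z_g$ are finite colimits, so they commute with both the Tate construction and $T$. Since the total cofiber of $U$ is $\bigotimes_ie_i^*K_i$, we obtain
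\[
C_*(Z_g;N)^{tC_p}\simeq T\Big(C_*\Big(Z_g;\bigotimes_{i=1}^ke_i^*K_i\Big)\Big)\simeq T\big(\tr_g(K_1\circ\cdots\circ K_k)\big).
\]
The last step is (\ref{e:necklace}), because $e_k=[x_k,gx_1]$ on $Z_g$. By Fact \ref{f:tate}(\ref{f:tate2}), the dimension of $\pi_0(W^{tC_p})$ is the sum in the statement, and (\ref{e:upper}) completes the proof.
\end{proof}

\begin{strategy}\label{strategy}
We will choose $z_1,\ldots,z_k$ so that all the traces in Lemma \ref{l:smith} have nonzero, finite dimensional homology, and number them so that the identity permutation attains the maximum. Each $g$ with $g^p=1$ to which Remark \ref{r:sections}(\ref{r:untwist}) applies then contributes that maximum to the sum. There can be at most $p^k$ such elements. What remains is to find many of them.
\end{strategy}

\section{Main result}\label{s:main}

We begin with an algebraic lemma, which is the source of the logarithmic bound on $m$. Let $A$ be a cohomologically graded dg $\F$-algebra with a second grading $A=A_0\oplus\cdots\oplus A_d$, called \emph{weight}, that is compatible with products. Assume that its differential is $\partial=\partial_0+\partial_1$, where $\partial_i$ raises weight by $i$. Write $A_+$ for the ideal of elements of positive weight.

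A \emph{Maurer--Cartan element} is an element $\tau\in A_+^1$ with $\partial\tau+\tau^2=0$. The units of $A^0$ act on $A^1$ by
\[
u\cdot a\coloneqq uau^{-1}-(\partial u)u^{-1}.
\]
The subgroup $1+A^0_+$ preserves the set of Maurer--Cartan elements, and two of these are \emph{gauge equivalent} when they lie in the same orbit of that subgroup. The proof below uses the Kuranishi normal form of deformation theory, for which see \cite{GM}.

\begin{lemma}\label{l:gauge}
Assume that $\h^1(A,\partial_0)$ is finite dimensional. Let $\sigma$ be a weight preserving automorphism of the dg algebra $A$ that induces the identity on $\h^1(A,\partial_0)$. If $q\geqslant d$ is a power of $p$, then every Maurer--Cartan element $\tau$ is gauge equivalent to $\sigma^q\tau$.
\end{lemma}

\begin{proof}
Choose a decomposition $A^1_+=B\oplus H\oplus C$, compatible with weights, in which $B$ is the image of $\partial_0$ and $B\oplus H$ is its kernel. Choose weight preserving linear maps $s\colon A_+^1\to A_+^0$ and $s'\colon A_+^2\to C$ with $\partial_0s=\pr_B$ and $s'\partial_0=\pr_C$. Call an element of $A^1_+$ \emph{normal} if its component in $B$ is zero.

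Induction on weight defines a map $\kappa\colon H\to A^1_+$ by
\begin{equation}\label{e:kappa}
\kappa(x)=x-s'\big(\partial_1\kappa(x)+\kappa(x)^2\big).
\end{equation}
A normal Maurer--Cartan element $\tau$ satisfies this recursion with $x=\pr_H\tau$, since $\pr_C\tau=s'\partial_0\tau$. Hence $\tau=\kappa(\pr_H\tau)$.

For $a\in A^1_+$ and $v\in A^0_+$, expanding $(1+v)^{-1}$ gives
\[
(1+v)\cdot a=a-\partial_0v+\rho(v,a),
\]
where $\rho(v,a)$ is $-\partial_1v$ plus a signed sum of products of at least two factors taken from $a$, $v$ and $\partial v$. The component of $\rho(v,a)$ of weight $n$ involves only components of $v$ of smaller weight. There is thus a unique $v=v(a)$ with
\begin{equation}\label{e:v}
v=s\big(a+\rho(v,a)\big),
\end{equation}
and $\nu(a)\coloneqq(1+v(a))\cdot a$ is normal. Define
\[
f\colon H\longrightarrow H,\qquad f(x)=\pr_H\,\nu(\sigma\kappa(x)).
\]
If $\kappa(x)$ is a Maurer--Cartan element, then $\kappa(f(x))=\nu(\sigma\kappa(x))$ is one too, and it is gauge equivalent to $\sigma\kappa(x)$. Every Maurer--Cartan element is gauge equivalent to some $\kappa(x)$, and $\sigma$ preserves gauge equivalence. It therefore suffices to prove that $f^q$ is the identity.

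Choose linear coordinates on $H$ that are homogeneous for the weight, and give a coordinate of weight $n$ \emph{height} $n-1$. The height of a monomial is the sum of the heights of its factors. Let $V_j$ be the space of functions $H\to\F$ spanned by the monomials of height at most $j$, with $V_{-1}=0$. Consider the following spaces of functions from $H$ to $A_+$:
\[
\cV\coloneqq\bigoplus_{n\geqslant1}V_{n-1}\otimes A_n
\qquad\text{and}\qquad
\cV'\coloneqq\bigoplus_{n\geqslant1}V_{n-2}\otimes A_n.
\]
Both are stable under weight preserving linear maps, and
\[
\partial_1\cV\subseteq\cV'\qquad\text{and}\qquad\cV\cV\subseteq\cV'\subseteq\cV.
\]
By induction on weight in (\ref{e:kappa}), the function $\kappa$ lies in $\cV$ and $\kappa(x)\equiv x$ modulo $\cV'$. Put $a=\sigma\kappa(x)$. The same induction in (\ref{e:v}) shows that $v(a)$ lies in $\cV$ and $\rho(v(a),a)$ lies in $\cV'$, as functions of $x$. The hypothesis on $\sigma$ says that $\sigma x\in x+B$, so
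\[
f(x)\equiv\pr_H(\sigma x)=x\pmod{\cV'}.
\]

In other words, if $\xi$ is a coordinate of height $j$, then $f^*\xi-\xi$ lies in $V_{j-1}$. As $f^*$ is a ring homomorphism and $V_iV_j\subseteq V_{i+j}$, it follows that $(f^*-1)V_j\subseteq V_{j-1}$ for all $j\geqslant0$. Since $q\geqslant d$ is a power of $p$, the operator
\[
(f^*)^q-1=(f^*-1)^q
\]
vanishes on $V_{d-1}$. This space contains all the coordinates, so $f^q$ is the identity.
\end{proof}

To apply the lemma we recall an explicit model for the cohomology of the local system $\cL$ from Example \ref{ex:loops}.

\begin{fact}\label{f:brown}
Let $\Gamma\simeq\Omega Y$ be a topological group with classifying space $Y$, as in \cite{Milnor}, and let $\Lambda$ be its dg algebra of normalized singular chains. Let $A_n$ be the space of functions from the $n$-simplices of $Y$ to $\Lambda$; a function with values in $\Lambda_i$ has cohomological degree $n-i$. Then $A=A_0\oplus\cdots\oplus A_d$ is a dg algebra of the kind considered above. Its product is the cup product, $\partial_0$ is induced by the differential of $\Lambda$, and $\partial_1$ is the simplicial coboundary with the first and last faces omitted.

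There is a Maurer--Cartan element $\tau$ such that
\[
(A,\ \partial+[\tau,-])\simeq C^*(Y;\cL),
\]
compatibly with restriction to the vertices of $Y$. Namely, $\tau$ is Brown's twisting cochain \cite{Brown} for the universal bundle, plus the cochain with value $1$ on every edge; the commutator with the latter restores the two omitted faces. This element describes the local system of free $\Lambda$-modules of rank one given by the fibers of the universal bundle, and both sides compute its derived endomorphisms. See \cite{Holstein} for this description of maps between local systems.
\end{fact}

Part (\ref{l:lift1}) of the next lemma is a standard argument, used for instance by Jones and McCleary \cite{JM}. The point of part (\ref{l:lift2}) is the small value of $q$.

\begin{lemma}\label{l:lift}
Assume that $G$ acts trivially on $\h_*(\Omega X)$. The image of the restriction map $\h^{-*}(Y;\cL)\to\h_*(\Omega Y)$ contains the following elements:
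\begin{enumerate}
\item\label{l:lift1} a positive power of each central element $\zeta\in\h_*(\Omega X)$ of even degree;
\item\label{l:lift2} the element $g^q$, for each $g\in G$ and each power $q\geqslant d$ of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the model in Fact \ref{f:brown}. The algebra $\h_*(\Lambda)$ is generated by $\h_*(\Omega X)$ and $\h_0(\Lambda)=\F G$, and conjugation by $G$ induces the given action on $\h_*(\Omega X)$. As $G$ is abelian and acts trivially, both $\zeta$ and $g$ are central in $\h_*(\Lambda)$.

(\ref{l:lift1}) Filtering by weight gives a multiplicative spectral sequence whose first page consists of the cochains on $Y$ with values in $\h_*(\Lambda)$. The constant $0$-cochain $\zeta$ is central there, so any of its powers that survives to a later page is central on that page. The differential of the $p$th power of a central element of even degree is zero. There are at most $d$ nonzero differentials, and hence $\zeta^{p^d}$ is a permanent cycle.

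(\ref{l:lift2}) Choose $\gamma\in\Gamma$ in the component $g$, and regard it as a constant $0$-cochain. It is a unit of $A^0$ with $\partial\gamma=0$. Conjugation by $\gamma$ is a weight preserving automorphism $\sigma$ of the dg algebra $A$, and it induces the identity on $\h^*(A,\partial_0)$ because $g$ is central in $\h_*(\Lambda)$. The space $\h^1(A,\partial_0)$ is finite dimensional, since $Y$ is finite and $\h_*(\Lambda)$ is of finite type. Lemma \ref{l:gauge} provides $u\in1+A_+^0$ with
\[
u\cdot\tau=\sigma^q\tau=\gamma^q\cdot\tau.
\]
Thus $t\coloneqq u^{-1}\gamma^q$ satisfies $t\cdot\tau=\tau$, which is the equation $\partial t+[\tau,t]=0$. The value of the cocycle $t$ at every vertex is $\gamma^q$.
\end{proof}

We write $G^{(q)}$ for the subgroup of $q$th powers in $G$.

\begin{theorem}\label{t:main}
Let $X$ be a simply connected finite complex of dimension $d$ and loop rank at most $k$. Let $G$ be a finite abelian $p$-group that acts freely on $X$ and trivially on $\h_*(\Omega X)$. If $q\geqslant d$ is a power of $p$, then $G^{(q)}$ is generated by $k$ elements.
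\end{theorem}

\begin{proof}
Choose central elements $\zeta_1,\ldots,\zeta_k$ of positive even degree such that $\h_*(\Omega X)$ is a finitely generated module over the subalgebra $S$ that they generate. This property is kept when each $\zeta_i$ is replaced by a power. By Lemma \ref{l:lift}(\ref{l:lift1}) and Remark \ref{r:sections}(\ref{r:central}), we may therefore assume that each $\zeta_i$ is induced by a map of kernels $z_i\colon\Sigma^{a_i}\Delta\to\Delta$. Form $K_i$ and $K_w$ as in Notation \ref{n:koszul}.

For any kernel $M$ one has $M\circ K_i\simeq\cone(M\circ z_i)$. The $S$-module $\h_*((M\circ K_i)(x,x))$ is thus an extension of a shift of the kernel of $\zeta_i$ on $\h_*(M(x,x))$ by its cokernel. Starting from $M=\Delta$, we find that $\h_*(K_w(x,x))$ is a finitely generated $S$-module on which every $\zeta_i$ is nilpotent. It is therefore finite dimensional. Since the $a_i$ are positive, it is zero in negative degrees and equal to $\F$ in degree zero. The complex $Y$ is finite, and the $p$-group $\pi_1Y$ can only act trivially on $\F$, so
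\[
0<h(\tr_gK_w)<\infty\qquad\text{for all }g\text{ and }w.
\]

We now follow Strategy \ref{strategy}. Renumber the $z_i$ so that $\mu\coloneqq h(\tr_1(K_1\circ\cdots\circ K_k))$ is the largest of the numbers $h(\tr_1K_w)$. Let $r$ be the minimal number of generators of $G^{(q)}$. This group contains $p^r$ elements $g$ with $g^p=1$. By Lemma \ref{l:lift}(\ref{l:lift2}) and Remark \ref{r:sections}(\ref{r:untwist}), each of them satisfies
\[
h\big(\tr_g(K_1\circ\cdots\circ K_k)\big)=\mu.
\]
Lemma \ref{l:smith} gives $p^r\mu\leqslant p^k\mu$, and hence $r\leqslant k$.
\end{proof}

When the integral loop homology has no torsion, the hypothesis on the action can be removed at a small cost.

\begin{corollary}\label{c:torsionfree}
Let $X$ be a simply connected finite complex of dimension $d$ and loop rank at most $k$. Suppose that $\h_*(\Omega X;\Z)$ is torsion-free and that the algebra $\h_*(\Omega X;\Q)$ is generated by $n$ elements. If a finite abelian $p$-group $G$ acts freely on $X$, and $q\geqslant 2nd$ is a power of $p$ with $n\geqslant1$, then $G^{(q)}$ is generated by $k$ elements.
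\end{corollary}

\begin{proof}
The group $G$ acts on the indecomposables of $\h_*(\Omega X;\Q)$ through a quotient, of exponent $p^b$ say. If $b\geqslant1$, then the cyclotomic polynomial of order $p^b$ divides a characteristic polynomial of degree at most $n$. Thus $p^{b-1}(p-1)\leqslant n$, and in every case $p^b\leqslant2n$.

An automorphism of a connected graded $\Q$-algebra that fixes the indecomposables is unipotent in each degree. If it has finite order, it is the identity. So $G'\coloneqq G^{(p^b)}$ acts trivially on $\h_*(\Omega X;\Q)$. In the absence of torsion it also acts trivially on $\h_*(\Omega X;\Z)$ and on $\h_*(\Omega X;\F)$. Now apply Theorem \ref{t:main} to $G'$ and the power $q/p^b\geqslant d$.
\end{proof}

\begin{corollary}\label{c:spheres}
Let $X$ be a finite complex of dimension $d$ that is homotopy equivalent to a product of $k\geqslant 1$ simply connected spheres. If a finite abelian $p$-group $G$ acts freely on $X$ and $q\geqslant2kd$ is a power of $p$, then $G^{(q)}$ is generated by $k$ elements. In particular, if $(\Z/p^m)^r$ acts freely on $X$ and $p^{m-1}\geqslant2kd$, then $r\leqslant k$.
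\end{corollary}

\begin{proof}
The algebra $\h_*(\Omega X;\Z)$ is the graded tensor product of $k$ algebras $\Z[y_i]$, one for each sphere. It is torsion-free, and it is a finitely generated module over the subalgebra generated by the central elements $y_i^2$. Corollary \ref{c:torsionfree} applies with $n=k$. For the last assertion take $q=p^{m-1}$, so that $G^{(q)}\cong(\Z/p)^r$.
\end{proof}

\begin{corollary}\label{c:primepower}
Let $X$ be a product of $k\geqslant 1$ simply connected spheres, of total dimension $d$, and let $n\geqslant d^4$ be a prime power. If $(\Z/n)^r$ acts freely on $X$, then $r\leqslant k$.
\end{corollary}

\begin{proof}
Write $n=p^m$. If $m=1$, then $p>3d$ and this is Hanke's theorem \cite{Hanke}. If $m\geqslant2$, then $p^{m-1}\geqslant\sqrt n\geqslant d^2\geqslant2kd$, and Corollary \ref{c:spheres} applies.
\end{proof}

\section{Examples}\label{s:examples}

\begin{example}
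A torus of rank $k$ acts freely on any product of $k$ odd dimensional spheres. So does $(\Z/p^m)^k$ for every $m$, and the bound in Corollary \ref{c:spheres} is sharp. For a concrete case, take
\[
X=S^3\times S^5\times S^7\times S^9,
\]
where $2kd=192$. Hanke's theorem applies to the primes $p>72$. At the smallest odd primes, Corollary \ref{c:spheres} shows that $(\Z/3^6)^5$, $(\Z/5^5)^5$ and $(\Z/7^4)^5$ do not act freely on $X$.

Here one can do better. The spheres have distinct dimensions, so a group of odd order fixes the indecomposables of $\h_*(\Omega X;\Q)$, and it therefore acts trivially on loop homology. Theorem \ref{t:main} then requires only $p^{m-1}\geqslant24$, which excludes $(\Z/81)^5$ and $(\Z/p^3)^5$ for every $p\geqslant5$.
\end{example}

\begin{example}\label{e:lie}
Let $X$ be a simply connected compact Lie group of rank $\ell\geqslant1$ and dimension $d$. By a theorem of Bott \cite{Bott}, $\h_*(\Omega X;\Z)$ is torsion-free, and rationally it is a polynomial algebra on $\ell$ generators. By Fact \ref{f:FHT}, the loop rank of $X$ is at most $\ell$ at every prime, including the torsion primes of $X$. Corollary \ref{c:torsionfree} shows that if $(\Z/p^m)^r$ acts freely on the manifold $X$ and $p^{m-1}\geqslant2\ell d$, then $r\leqslant\ell$. Translation by a maximal torus attains this bound.

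These spaces also show that Theorem \ref{t:main} is false with $q=1$. The exceptional group $\mathrm{G}_2$ has rank $2$, but it contains $(\Z/2)^3$; see \cite{BS}. This subgroup acts freely by translations, and it acts trivially on loop homology because $\mathrm{G}_2$ is connected.
\end{example}

The dimension of $X$ enters Theorem \ref{t:main} only through Lemma \ref{l:gauge}. Example \ref{e:lie} shows that some power has to be taken, but not that this power has to grow with the dimension.

\begin{question}
Does Theorem \ref{t:main} hold with $q=p$? In particular, if $(\Z/p^2)^r$ acts freely on a product of $k$ simply connected spheres, and trivially on its integral homology, must $r\leqslant k$?
\end{question}

\end{document}
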